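\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sK}{\mathsf K}
\newcommand{\sI}{\mathsf I}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sh}{\mathsf h}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sff}{\mathsf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

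\begin{document}

\title[Infraparticle states: the optimal rate]{Infraparticle Scattering States in
Non-Relativistic QED: The Optimal Rate of Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the Bloch--Nordsieck approximation to an infraparticle scattering state
converges in non-relativistic QED. The approximating vector involves neither an infrared cutoff
nor a cell partition, and the finestructure constant is arbitrary. For a smooth photon cloud and
an electron wave function of Sobolev class $H^s$, supported in an open set of subluminal momenta
of full measure, the error at time $t$ is $O(t^{-s})$. This is optimal for every $s$. For the
states of Chen, Fr\"ohlich and Pizzo, which have a sharp photon threshold and a $C^1$ wave
function, the optimal rate is $t^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Bloch and Nordsieck \cite{BN} predicted that a scattered electron is accompanied by a coherent
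cloud of infinitely many soft photons, whose shape is fixed by the velocity of the electron.
Kulish and Faddeev \cite{FK} built a formal scattering theory on this picture. Its mathematical
study began with Fr\"ohlich's work on Nelson's model \cite{Fr}, and the scattering states of that
model were constructed by Pizzo \cite{P1,P2}.

For non-relativistic QED the construction is due to Chen, Fr\"ohlich and Pizzo \cite{CFP1,CFP2}.
Their main result, \cite[Theorem III.2]{CFP1}, concerns a small finestructure constant $\alpha$
and a $C^1$ wave function supported in $\{0<|P|<1/3\}$. It states that certain time-dependent
vectors converge like $t^{-\rho'}$, for an unspecified $\rho'>0$. These vectors involve a
time-dependent infrared cutoff and a partition of momentum space into cells, which shrink like a
small power of $t$.

Beaud, Dybalski and Graf \cite{BDG} found an approximating vector for the weakly coupled Nelson
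model that needs neither device. They computed its time derivative and proved convergence to a
non-zero limit. Their theorem gives no rate and does not identify the norm of the limit. As they
point out, it was not known whether the dressed ground states are differentiable in the momentum,
so that their proof returns to the cutoff model and to the bounds of \cite{DP}.

We use the analogue of their vector in QED and find the exact rate of convergence, at every
coupling. For a wave function in $H^s$ and a smooth cloud the rate is $t^{-s}$; it is faster than
any power if the wave function is smooth. For the states of \cite{CFP1} the rate is $t^{-1}$.
Neither bound can be replaced by a smaller one. The underlying mechanism is Huygens' principle.
The field of the cloud is negligible inside the light cone, so that only the tail of the electron
wave packet near or outside the cone contributes to the error. There the cloud produces a phase
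shift of order one.

To exploit this mechanism one needs smooth dependence of the dressed ground states on the
momentum. Earlier results of this kind include H\"older continuity \cite{CFP2} and a $C^2$ mass
shell \cite{FP} in QED, and an analytic mass shell in Nelson's model \cite{AH}, all at weak
coupling. At arbitrary coupling, Hasler and Siebert \cite{HS} proved that dressed ground states
exist for almost all $|P|<1$. Since these results do not suffice here, the required regularity is
proved in the Appendix.

Three limitations should be stated. The rates refer to the vector without cell partition; of the
discretized vectors of \cite{CFP1} we show only that they have the same limit. For a sharp photon
threshold and $s>1$ we do not determine the optimal rate. Finally, at large coupling a null set
of momenta is excluded.

\section{Definition of the model}

Let $\cF$ be the bosonic Fock space over $\mathfrak h=L^2(\RR^3\times\mathbb Z_2)$, with vacuum
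$\Omega$. The polarization index is suppressed, and $\int dk$ includes the sum over it. We write
$N$, $H^f$, $P^f$ for the photon number, energy and momentum, and
\[
 \phi(g)=b^*(g)+b(g),\qquad W(g)=e^{b^*(g)-b(g)},\qquad
 W(g)W(g')=e^{-i\operatorname{Im}\ip g{g'}}W(g+g').
\]
Scalar products, and $b(g)$, are antilinear in the first argument. Fix $\alpha>0$ and
$\Lambda>0$, choose real polarization vectors $\varepsilon(k)\perp k$, and put
$G(k)=\alpha^{1/2}|k|^{-1/2}\one_{|k|\le\Lambda}\,\varepsilon(k)$. After conjugation with
$e^{ix\cdot P^f}$, the Hamiltonian of \cite{CFP1} becomes
\[
 H=\tfrac12\big(-i\nabla_x-P^f+\phi(G)\big)^2+H^f\qquad\text{on }\cH=L^2(\RR^3_x;\cF).
\]
For every $\alpha$, it is selfadjoint on the domain of the Hamiltonian with $\alpha=0$
\cite{Hi,HH}. Hence the span of $C_0^\infty$ functions times vectors with finitely many photons of
bounded momenta is a core. The total momentum is now $-i\nabla_x$. Replacing it by $P\in\RR^3$
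gives the fiber Hamiltonian $H_P$, and we set $E_P=\inf\operatorname{spec}H_P$. The function
$P^2/2-E_P$ is a supremum of affine functions, and therefore convex.

The set of \emph{subluminal momenta} is
\[
 \cR=\{P:\ \text{there is }\nu<1\text{ with }E_{P-q}\ge E_P-\nu|q|\text{ for all }q\}.
\]
It contains the open unit ball for every $\alpha$. Indeed, $E_P\ge E_0$ for all $P$; see
\cite{Sp} or \cite[Section 2]{HS}. At points of differentiability, convexity then gives
$E_0\le E_{P-\nabla E_P}\le E_P-\frac12|\nabla E_P|^2$. So $(2E_P-2E_0)^{1/2}$ is $1$-Lipschitz,
which implies $E_{P-q}-E_P\ge-|P||q|$.

For real $f$ with $|f(k)|\le C|k|^{-3/2}\one_{|k|\le\Lambda}$, define
\begin{align*}
 \Pi_P[f]&=P-P^f+\phi(G+kf)-\int(2Gf+kf^2)\,dk,\\
 H_P[f]&=\tfrac12\Pi_P[f]^2+H^f-\phi(|k|f)+\int|k|f^2\,dk .
\end{align*}
These are closed forms on the form domain $\cQ$ of $1+H^f+(P^f)^2$, because $\phi(G+kf)$ and
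$\phi(|k|f)$ are bounded relative to $(H^f+1)^{1/2}$. If $f'$ is another such function and
$f'\in\mathfrak h$, then $W(f')H_P[f]W(f')^*=H_P[f+f']$, and likewise for $\Pi_P$. As
$\sigma\to0$, $H_P[f\one_{|k|>\sigma}]$ tends to $H_P[f]$ in norm as a map $\cQ\to\cQ^*$. Thus
$\inf\operatorname{spec}H_P[f]=E_P$.

For $|v|<1$ let $\omega_v=|k|-v\cdot k$ and $f_v=v\cdot G/\omega_v$. Where $v_P=\nabla E_P$
exists and $|v_P|<1$, the \emph{dressed fiber Hamiltonian} and the dressed velocity are
\[
 K_P=H_P[f_{v_P}],\qquad \Pi_P=\Pi_P[f_{v_P}].
\]
If $\Phi$ is a normalized ground state of $K_P$, then
$E_{P+q}\le E_P+q\cdot\ip\Phi{\Pi_P\Phi}+q^2/2$ for all $q$. Consequently,
\begin{equation}\label{HF}
 \ip\Phi{\Pi_P\Phi}=v_P .
\end{equation}

\subsection{Summary of contents}
Section \ref{s3} contains the spectral input, the approximating vector and the main theorem. The
norm of this vector is analyzed in Section \ref{s4}. The upper and lower bounds on the rate are
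proved in Section \ref{s5}, and Section \ref{s6} identifies the limit with the state of
\cite{CFP1}. The spectral input is established in the Appendix.

\section{Infraparticle scattering states}\label{s3}

\subsection{Key spectral properties}
Let $\ell(k)=\log(e+|k|^{-1})$ and $N_\ell=d\Gamma(\ell)$. For small $\mu>0$, let $\cD_\mu$ be
the space of vectors in the domain of $e^{\mu N_\ell}$ that contain no photons with
$|k|>\Lambda$. Its norm is $\|e^{\mu N_\ell}\cdot\|$.

\begin{theorem}\label{spec}
There is an open set $\cO\subset\cR$, with $\cR\setminus\cO$ of measure zero, such that the
following holds.
\begin{itemize}
\item[(I1)] $E_P$ is real analytic on $\cO$, and $|v_P|<1$ there.
\item[(I2)] Near each point of $\cO$, the space $\ker(K_P-E_P)$ has a constant finite dimension
$m\ge1$. It has an orthonormal basis that is real analytic in $P$ with values in $\cD_\mu$, for
some $\mu>0$.
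\item[(I3)] If $r<1$ and $\alpha$ is small enough, depending on $r$ and $\Lambda$, then $\cO$
contains the ball $|P|\le r$. On this ball $m=1$, the ground state is not orthogonal to $\Omega$,
and $\|\nabla^2E_P-1\|\le\frac12$.
\end{itemize}
\end{theorem}

\subsection{Definition of the approximating vector}
A \emph{wave function} is a map $\eta\in L^2(\RR^3;\cF)$, with compact support in $\cO$, such
that $\eta(P)\in\ker(K_P-E_P)$. For $m=1$ this means $\eta(P)=h(P)\Phi_P$ with a scalar function
$h$. Sobolev norms of $\eta$ are taken in $H^s(\RR^3;\cF)$.

The cloud is described by a real even \emph{profile} $\chi$, of one of two kinds. A \emph{smooth}
profile belongs to $C_0^\infty([-\Lambda,\Lambda])$ and equals $1$ near $0$. A \emph{sharp}
profile is $\one_{[-\kappa,\kappa]}$ with $0<\kappa\le\Lambda$, as in \cite{CFP1}. Put
$\chi_{t,x}(k)=\chi(|k|)e^{ik\cdot x-i|k|t}$ and $f_v^\sigma=f_v\one_{|k|>\sigma}$. The operator
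\[
 U_v^\sigma(t,x)=W(\chi_{t,x}f_v^\sigma)\,W(f_v^\sigma)^*
\]
undoes the dressing and adds a freely evolving cloud. Although $f_v\notin\mathfrak h$ for
$v\neq0$, it has the strong limit, as $\sigma\to0$,
\[
 U_v(t,x)=e^{i\vartheta_v}\,W\big((\chi_{t,x}-1)f_v\big),\qquad
 \vartheta_v=\int f_v^2\,\chi(|k|)\sin(|k|t-k\cdot x)\,dk .
\]
Following \cite{BDG}, we define
\begin{equation}\label{def}
 \Psi_\eta(t,x)=(2\pi)^{-3/2}\int e^{i(P\cdot x-E_Pt)}\,U_{v_P}(t,x)\,\eta(P)\,dP,\qquad
 \psi_\eta(t)=e^{iHt}\Psi_\eta(t,\cdot).
\end{equation}

\subsection{Statement of the main result}
We treat $t\to+\infty$. The incoming states are handled in the same way.

\begin{theorem}\label{main}
Let $\alpha,\Lambda>0$ be arbitrary, and let $\sK\subset\cO$ be compact. If the profile is sharp,
assume that $v_P\ne0$ on $\sK$. All wave functions below are supported in $\sK$.
\begin{itemize}
\item[(a)] The limit $\psi^{out}_\eta=\lim_{t\to\infty}\psi_\eta(t)$ exists in $\cH$ for every
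wave function, and $\|\psi_\eta^{out}\|=\|\eta\|_2$.
\item[(b)] Let $s\ge0$ for a smooth profile, and $0\le s\le1$ for a sharp one. Then
\[
 \|\psi_\eta(t)-\psi_\eta^{out}\|\le C_{s,\sK}\,t^{-s}\,\|\eta\|_{H^s},\qquad t\ge1 .
\]
\item[(c)] This rate is optimal. Suppose that $v_P\neq0$ at some interior point of $\sK$. For
every $s\ge0$ and every positive decreasing function $\delta(t)\to0$, there is a wave function
$\eta\in H^s$ with
\[
 \limsup_{t\to\infty}\ \delta(t)^{-1}\,t^{s}\,\|\psi_\eta(t)-\psi^{out}_\eta\|=\infty .
\]
For $s=1$, one can choose $\eta$ of class $C^1$.
\end{itemize}
\end{theorem}

In the next statement, $\psi_{h,\kappa}(t)$ is the discretized vector of \cite{CFP1}. It has an
infrared cutoff $t^{-\beta}$, a slow cutoff $t^{-\theta}$, and cells of size of order
$t^{-\epsilon}$. The proof in \cite{CFP1} takes $\beta$ large and $\epsilon$ small.

\begin{theorem}\label{comp}
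Let $\alpha$ be small and let $h,\kappa$ be as in \cite[Theorem III.2]{CFP1}. Suppose that
$\beta\ge2$, $0<\theta<1$ and $0<3\epsilon<\min\{\frac14,1-\theta\}$. Then $\psi_{h,\kappa}(t)$
converges to $\psi^{out}_\eta$, where the profile is $\one_{[-\kappa,\kappa]}$ and
$\eta(P)=e^{i\gamma_\infty(v_P,v_P)}h(P)\Phi_P$. Here $\Phi_P$ is the dressed ground state of
\cite{CFP1}, and $\gamma_\infty$ is the smooth function \eqref{ginf}.
\end{theorem}

Thus \eqref{def} approximates the scattering states of \cite{CFP1} with an error $O(t^{-1})$, and
no better rate holds for all $h\in C^1$.

\subsection{Strategy of convergence proof}
The time derivative of $\psi_\eta(t)$ is proportional to the classical vector potential of the
cloud at the position of the electron. This potential is small inside the light cone and of size
$1/|x|$ outside. An $H^s$ wave packet has norm $O(t^{-s})$ outside the cone, which suggests (b).

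The difficulty is that each derivative of $U_{v_P}$ in $P$ costs a power of $\log t$. The usual
stationary phase estimates therefore give neither uniform boundedness on $L^2$ nor the exact rate.
We show instead that the logarithms enter $\|\Psi_\eta\|^2$ only through a positive definite
kernel with unit diagonal. Such a kernel does no harm in an $L^2$ estimate.

\section{Uniform boundedness and the limiting norm}\label{s4}

By (I2) and a partition of unity, every wave function supported in $\sK$ is a finite sum of terms
$h(P)\Phi(P)$ with $\|h\|_{H^s}\le C\|\eta\|_{H^s}$. Here the functions
$\Phi\in C_0^\infty(\cO;\cD_\mu)$ are independent of $\eta$, satisfy $K_P\Phi(P)=E_P\Phi(P)$, and
are supported in a small compact neighborhood $\sK'$ of $\sK$. In the sharp case we take
$v_P\ne0$ on $\sK'$. Fix $\nu$ with $\max_{\sK'}|v_P|<\nu<1$. Throughout, $t\ge1$.

Write $f_v(k)=|k|^{-3/2}\one_{|k|\le\Lambda}\,\sff_v(\hat k)$, with
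$\sff_v\in L^2(S^2\times\mathbb Z_2)$.

\begin{lemma}\label{U}
Let $1\le R\le t+|x|\le2R$ and $|v|,|v'|\le\nu$.
\begin{itemize}
\item[(i)] For multi-indices $n$, we have
$\|\partial_v^nU_v\varphi\|\le C_n(\log2R)^{|n|/2}\|(N+1)^{|n|/2}\varphi\|$.
\item[(ii)] For $\varphi,\varphi'\in\cD_\mu$,
\[
 \ip{U_v\varphi}{U_{v'}\varphi'}
 =e^{-\|\sff_v-\sff_{v'}\|^2\log R}\;\mathsf b(v,v';\varphi,\varphi'),
\]
where the sesquilinear form $\mathsf b$ on $\cD_\mu$, and each of its derivatives in $v,v'$, is
bounded uniformly in $t,x,R$.
\end{itemize}
\end{lemma}

\begin{proof}
Uniformly in $\tau\in\RR$,
\[
 \int_0^\Lambda|\chi(r)e^{-ir\tau}-1|^2\,\frac{dr}r=2\log\langle\tau\rangle+O(1),\qquad
 \int_0^\Lambda\chi(r)\sin(r\tau)\,\frac{dr}r=O(1).
\]
We use this with $\tau=t-\omega\cdot x$, $\omega\in S^2$. The second estimate shows that
$\vartheta_v$ and its derivatives are bounded. The first shows that $d_v=(\chi_{t,x}-1)f_v$ and
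its derivatives have squared norm $O(\log2R)$. Since $\ip{d_v}{d_{v'}}$ is real,
$U_v^*U_{v'}=e^{i(\vartheta_{v'}-\vartheta_v)}W(d)$ with $d=d_{v'}-d_v$. Differentiation gives
(i).

Normal ordering yields
\[
 \ip{U_v\varphi}{U_{v'}\varphi'}=e^{i(\vartheta_{v'}-\vartheta_v)}\,e^{-\|d\|^2/2}\,
 \ip{e^{b(d)}\varphi}{e^{-b(d)}\varphi'}.
\]
We have $\int_{S^2}|\log(\langle t-\omega\cdot x\rangle/R)|\,d\omega\le C$. For $|x|\le t/2$ the
integrand is bounded, and for $|x|\ge t/2$ one uses the local integrability of the logarithm.
Hence $\frac12\|d\|^2-\|\sff_v-\sff_{v'}\|^2\log R$ is bounded, with all derivatives. Finally,
\[
 e^{b(d)}e^{-\mu N_\ell}=e^{-\mu N_\ell/2}\,e^{b(e^{-\mu\ell/2}d)}\,e^{-\mu N_\ell/2},
\]
and $e^{-\mu\ell/2}d$ is bounded in $\mathfrak h$, with all derivatives, uniformly in $t,x$. Since
$\|b(g)^ne^{-\mu N/2}\|\le C^n\|g\|^n\sqrt{n!}$, the exponential series converges, and (ii)
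follows.
\end{proof}

An \emph{amplitude} is a function $F(P,x)\in\cD_\mu$ that is measurable in $x$, and smooth in $P$
with support in $\sK'$. For $X\subset\RR^3$, let
$[F]_X=\sup_{x\in X}\|F(\cdot,x)\|_{C^j(\RR^3;\cD_\mu)}$, where $j$ is large enough for the
estimate in question. Let $\check h$ be the inverse Fourier transform of $h$, and set
\[
 I_t[F]h(x)=(2\pi)^{-3/2}\int e^{i(P\cdot x-E_Pt)}\,U_{v_P}(t,x)F(P,x)\,h(P)\,dP .
\]

\begin{lemma}\label{L2}
Let $R\ge1$ and $X\subset\{x:R\le t+|x|\le2R\}$.
\begin{itemize}
\item[(i)] $\|I_t[F]h\|_{L^2(X)}\le C[F]_X\|h\|_2$.
\item[(ii)] If $|x-tv_P|\ge2cR$ for all $x\in X$ and $P\in\sK'$, then for every $n$,
\[
 \|I_t[F]h\|_{L^2(X)}\le
 C_{n,c}\,[F]_X\big(\|\one_{cR\le|y|\le4R}\,\check h\|_2+R^{-n}\|h\|_2\big).
\]
\item[(iii)] $\|I_t[F]h\|\le C[F]_{\RR^3}\|h\|_2$.
\end{itemize}
The constants do not depend on $t$ or $R$.
\end{lemma}

\begin{proof}
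(i) Let $\zeta_P=W(\sqrt{2\log R}\;\sff_{v_P})\Omega$, a unit vector in the Fock space over
$L^2(S^2\times\mathbb Z_2)$. By Lemma \ref{U}(ii),
\[
 \ip{U_{v_P}F(P,x)}{U_{v_{P'}}F(P',x)}=\ip{\zeta_P}{\zeta_{P'}}\,\mathcal A_x(P,P'),
\]
where $\mathcal A_x$ is smooth, supported in $\sK'\times\sK'$, and has derivatives $O([F]_X^2)$.
Therefore $\mathcal A_x=\iint\hat{\mathcal A}_x(y,y')e^{-iP\cdot y+iP'\cdot y'}dy\,dy'$ with
$|\hat{\mathcal A}_x|\le C[F]_X^2\langle y\rangle^{-4}\langle y'\rangle^{-4}$. The function
\[
 \tilde u(x)=(2\pi)^{-3/2}\int_{\sK'}e^{i(P\cdot x-E_Pt)}h(P)\,\zeta_P\,dP
\]
has $L^2$ norm at most $\|h\|_2$, by Plancherel's theorem. For $x\in X$,
\[
 \|I_t[F]h(x)\|^2=\iint\hat{\mathcal A}_x(y,y')\ip{\tilde u(x+y)}{\tilde u(x+y')}\,dy\,dy'
 \le C[F]_X^2\Big(\int\frac{\|\tilde u(x+y)\|}{\langle y\rangle^{4}}\,dy\Big)^2 .
\]
Young's inequality gives (i).

(ii) Apply (i) to the part of $\check h$ in $cR\le|y|\le4R$. The remaining part is acted on by the
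kernel $(2\pi)^{-3}\int e^{i(P\cdot(x-y)-E_Pt)}U_{v_P}F\,dP$. For these $y$ the gradient of the
phase satisfies $|x-y-tv_P|\ge c'(R+|y|)$, and its higher derivatives are $O(R)$. By repeated
integration by parts and Lemma \ref{U}(i), the kernel is $O([F]_X(R+|y|)^{-n})$ for every $n$.

(iii) Cover $\RR^3$ by the sets $R\le t+|x|\le2R$ with $R=2^jt$, $j\ge0$. Use (i) for $j\le1$, and
(ii) with $c=\frac14$ for $j\ge2$. The annuli $R/4\le|y|\le4R$ have bounded overlap, so the
squares can be summed.
\end{proof}

In particular,
\begin{equation}\label{bdd}
 \sup_{t\ge1}\|\psi_\eta(t)\|\le C\|\eta\|_2 .
\end{equation}
The next lemma replaces the velocity $v_P$ by the mean velocity of the electron. For $y\in\RR^3$,
put
\[
 w=\frac{x-y}t,\qquad u[\xi](x)=(2\pi)^{-3/2}\int e^{i(P\cdot(x-y)-E_Pt)}\,\xi(P)\,dP .
\]

\begin{lemma}\label{freeze}
Let $\xi$ be smooth with values in $\cD_\mu$ and supported in $\sK'$. For $|v|\le\nu$, let
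$Z_v=Z_v(t,x)$ be operators $\cD_\mu\to\cF$ with
$\|\partial_v^nZ_v\|\le C_n\log^{|n|}(1+t+|x|)$. Then, uniformly in $|y|\le5t$,
\[
 \big\|u[Z_{v_P}\xi]-\one_{|w|\le\nu}\,Z_w\,u[\xi]\big\|\le Ct^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $|w|>\nu$ the phase is non-stationary, and the first term is $O(|x-y|^{-n})$ for every $n$.
For $|w|\le\nu$, write $Z_{v_P}-Z_w=(v_P-w)\cdot\int_0^1\nabla Z_{w+r(v_P-w)}\,dr$. Multiplication
of the exponential by $v_P-w$ is the same as applying $it^{-1}\nabla_P$ to it. After one
integration by parts, the difference equals $t^{-1}u[\Xi(\cdot,x)](x)$, where
$\|\Xi(\cdot,x)\|_{C^4}\le C\log^6(1+t)$. Expand $\Xi$ in a Fourier integral in $P$. The norm of
$u[\Xi(\cdot,x)](x)$ is then at most
$C\log^6(1+t)\,(\langle\cdot\rangle^{-4}*|u[\one_{\sK'}]|)(x)$, and Young's inequality applies.
\end{proof}

Take $y=0$ and $Z_v=U_v$, and then $Z_v=1$. Since $U_w$ is unitary, we obtain
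\begin{equation}\label{norm}
 \big\|\Psi_\eta(t)-\one_{|w|\le\nu}U_w\,u[\eta]\big\|\to0,\qquad\|\psi_\eta(t)\|\to\|\eta\|_2 .
\end{equation}
This holds first for smooth wave functions, and then for all of them by \eqref{bdd}.

\section{Proof of convergence of $\psi_\eta(t)$}\label{s5}

\subsection{The time derivative}
The vector potential of the cloud is
\begin{equation}\label{a}
 a_v(t,x)=2\operatorname{Re}\ip G{\chi_{t,x}f_v}
 =\int_{S^2}s_v(\omega)\,\hat\chi(t-\omega\cdot x)\,d\omega,
\end{equation}
where
\[
 s_v(\omega)=2\alpha\,\frac{v-(v\cdot\omega)\omega}{1-v\cdot\omega},\qquad
 \hat\chi(\tau)=\int_0^\infty\chi(r)\cos(r\tau)\,dr .
\]
Let $\bar s(z)$ be the integral of $s_v$, with respect to the azimuthal angle, over the circle
$\omega\cdot x=z|x|$.

\begin{lemma}\label{pot}
The following bounds hold uniformly in $|v|\le\nu$, and also for all derivatives in $v$.
\begin{itemize}
\item[(i)] $|a_v|\le C/(t+|x|)$.
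\item[(ii)] If $|x|\le\nu t$, then $|a_v|\le C_nt^{-n}$ for a smooth profile, and
$|a_v|\le C/(t|x|)$ for a sharp one.
\end{itemize}
Moreover, $|x|a_v-\pi\bar s(t/|x|)\to0$ as $|x|\to\infty$, uniformly in $|v|\le\nu$ and
$t\le\frac23|x|$.
\end{lemma}

\begin{proof}
The function $\hat\chi$ is a Schwartz function or equals $\sin(\kappa\tau)/\tau$. This proves (i)
for $|x|\le t/2$, and (ii) in the smooth case. The primitive $Y(\tau)=-\int_\tau^\infty\hat\chi$
is bounded. It is $O(1/\tau)$ as $\tau\to+\infty$, and it tends to $-\pi$ as $\tau\to-\infty$.
Also $|\bar s'(z)|\le C(1-z^2)^{-1/2}$. All remaining claims follow from
\[
 |x|\,a_v=\int_{-1}^1\bar s'(z)\,Y(t-z|x|)\,dz-\Big[\bar s(z)\,Y(t-z|x|)\Big]_{z=-1}^{z=1}.
 \qedhere
\]
\end{proof}

The following identity is the QED version of the formula of \cite{BDG}. Note that $\Pi_P$ maps
$\cD_\mu$ into $\cD_{\mu/2}$, smoothly in $P$.

\begin{lemma}\label{cook}
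Let $\eta=h\Phi$ as in Section \ref{s4}, and put
\[
 \cE_t=I_t[F_t]h,\qquad F_t(P,x)=\big(a_{v_P}(t,x)\cdot\Pi_P+\tfrac12a_{v_P}(t,x)^2\big)\Phi(P).
\]
Then $\|\cE_t\|\le Ct^{-1}\|h\|_2$, and
$\psi_\eta(t_2)-\psi_\eta(t_1)=i\int_{t_1}^{t_2}e^{iHt}\cE_t\,dt$.
\end{lemma}

\begin{proof}
The bound follows from Lemmas \ref{L2}(iii) and \ref{pot}(i). Fix $P$ and write $v=v_P$. We have
\[
 W(\chi_{t,x}f^\sigma_v)=e^{ix\cdot P^f-itH^f}\,W(\chi f_v^\sigma)\,e^{-ix\cdot P^f+itH^f}.
\]
On functions of $(t,x)$, this operator therefore commutes with $-i\nabla_x-P^f$ and with
$H^f-i\partial_t$. It shifts $\phi(G)$ by the divergence-free field
$a^\sigma=2\operatorname{Re}\ip G{\chi_{t,x}f_v^\sigma}$. Hence
\[
 (H-i\partial_t)\,e^{i(P\cdot x-E_Pt)}U_v^\sigma\Phi
 =e^{i(P\cdot x-E_Pt)}U^\sigma_v\Big(H_P[f_v^\sigma]-E_P+a^\sigma\cdot\Pi_P[f_v^\sigma]
 +\tfrac12(a^\sigma)^2\Big)\Phi .
\]
Since $\Phi(P)\in\cD_\mu$, the vector $(H_P[f^\sigma_v]-E_P)\Phi(P)$ tends to $0$ in norm as
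$\sigma\to0$. Pair the identity with a vector $\varphi$ from the core described in Section II,
integrate over $t$, let $\sigma\to0$, and integrate against $h(P)\,dP$. This gives
\[
 \ip\varphi{\Psi_\eta(t_2)-\Psi_\eta(t_1)}
 =-i\int_{t_1}^{t_2}\big(\ip{H\varphi}{\Psi_\eta(t)}-\ip\varphi{\cE_t}\big)\,dt .
\]
As $\Psi_\eta(t)$ and $\cE_t$ are bounded in $\cH$, this extends to all $\varphi\in D(H)$.
Duhamel's formula follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}, parts (a) and (b)}
Let $s>0$, with $s\le1$ in the sharp case. We claim that
\begin{equation}\label{Ebd}
 \|\cE_t\|\le Ct^{-1-s}\|h\|_{H^s}.
\end{equation}
If $|x|\ge\nu t$, then $|x-tv_P|\ge c(t+|x|)$ on $\sK'$. On the part of this region where
$R\le t+|x|\le2R$, we have $[F_t]\le C/R$. By Lemma \ref{L2}(ii), this part contributes at most
$CR^{-1-s}\|h\|_{H^s}$. We sum over $R=2^jt$.

For a smooth profile, the region $|x|\le\nu t$ contributes $O(t^{-n}\|h\|_2)$, by Lemmas
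\ref{L2}(i) and \ref{pot}(ii). For a sharp profile, choose $0<\nu_0<\min_{\sK'}|v_P|$. The region
$\nu_0t\le|x|\le\nu t$ contributes $O(t^{-2}\|h\|_2)$, by the same lemmas. In the region
$|x|\le\nu_0t$, Lemma \ref{L2}(ii) applies with $[F_t]\le C/t$ and gives
$Ct^{-1-s}\|h\|_{H^s}$. This proves \eqref{Ebd}.

Integration in $t$ yields convergence and (b) for $s>0$. By \eqref{bdd} and density, the limit
exists for all wave functions, and (b) holds for $s=0$. The norm of the limit is given by
\eqref{norm}.\qed

\medskip\noindent\textbf{Remark.} Hard photons can be added without changing the rate. Suppose that
the vector field $\sum_{\rm pol}\varepsilon g$ is smooth with compact support in
$\{0<|k|\ne\Lambda\}$, and multiply $\Psi_\eta(t,x)$ by $W(ge^{ik\cdot x-i|k|t})$. In Lemma
\ref{cook}, this unitary factor appears in front of $\cE_t$, and the free wave
$2\operatorname{Re}\ip G{ge^{ik\cdot x-i|k|t}}$ is added to $a_v$. This wave satisfies the bounds
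(i) and (ii) of Lemma \ref{pot}, so that (a) and (b) remain true.

\subsection{Proof of Theorem \ref{main}, part (c)}
Fix a smooth wave function $\eta\ne0$, supported in the part of $\sK$ where $v_P\ne0$, and a unit
vector $\mathbf n$. We translate the electron out of the light cone, setting $y=5R\mathbf n$ and
$\eta_R=e^{-iP\cdot y}\eta$. Let $\psi$, $\Psi$, $\cE_t$ correspond to $\eta_R$, and let
$t=\tau R$ with $1\le\tau\le2$.

Apply Lemma \ref{freeze} with $Z_v=U_v$, and with $Z_v$ a component of $Ra_vU_v$. The term
$a_v^2$ is $O(R^{-2})$. Hence, as $R\to\infty$,
\[
 R\,\ip{\Psi(t)}{\cE_t}=\int_{|w|\le\nu}R\,a_w(t,x)\cdot\ip{u[\eta](x)}{u[\Pi_P\eta](x)}\,dx+o(1).
\]
In this integral $x=R(5\mathbf n+\tau w)$, so that $t\le\frac23|x|$. By Lemma \ref{pot},
$Ra_w(t,x)$ converges uniformly to a function $\mathsf a(\tau,w)$ that is smooth in $w$. It is a
positive multiple of the integral of $s_w$ over the circle
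$\omega\cdot(5\mathbf n+\tau w)=\tau$. Since $w\cdot s_w(\omega)>0$ unless $\omega$ is parallel to
$w$, we have $w\cdot\mathsf a(\tau,w)>0$ for $w\ne0$. Now use Lemma \ref{freeze} with
$Z_v=\mathsf a(\tau,v)$, Plancherel's theorem and \eqref{HF}:
\[
 R\,\ip{\Psi(t)}{\cE_t}\longrightarrow\int v_P\cdot\mathsf a(\tau,v_P)\,\|\eta(P)\|^2\,dP>0 .
\]
By dominated convergence, $|\int_R^{2R}\ip{\psi}{\dot\psi}\,dt|$ has a positive limit. On the
other hand,
\[
 \int_R^{2R}\ip\psi{\dot\psi}\,dt=\ip{\psi^{out}}{\psi(2R)-\psi(R)}
 +\int_R^{2R}\ip{\psi-\psi^{out}}{\dot\psi}\,dt,
\]
and $\|\dot\psi\|\le C/t$. Consequently, for large $R$,
\begin{equation}\label{low}
 \sup_{R\le t\le2R}\|\psi_{\eta_R}(t)-\psi^{out}_{\eta_R}\|\ge c>0 .
\end{equation}
If (c) were false, the uniform boundedness principle would give
$\|\psi_{\eta'}(t)-\psi_{\eta'}^{out}\|\le C\delta(t)t^{-s}\|\eta'\|_{H^s}$ for all wave functions
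$\eta'$ supported in $\sK$. This contradicts \eqref{low}, because $\|\eta_R\|_{H^s}\le CR^s$. The
argument for $C^1$ is the same, since $\|\eta_R\|_{C^1}\le CR$.\qed

\section{Comparison with the discretized scattering states}\label{s6}

We prove Theorem \ref{comp}. Let $E^\sigma_P$ be the ground state energy with infrared cutoff
$\sigma$, let $v_P^\sigma=\nabla E_P^\sigma$, and let $\Phi^\sigma_P$ be the dressed ground state
of \cite{CFP1}. Its overlap with $\Omega$ is real and of fixed sign. We use the following part of
\cite[Theorem III.1]{CFP1}, proved in \cite{CFP2}: for small $\alpha$, uniformly in $|P|<1/3$,
\[
 |E^\sigma_P-E_P|\le C\sigma,\qquad|v_P^\sigma-v_P|+\|\Phi_P^\sigma-\Phi_P\|\le C\sigma^{1/4}.
\]
The dressed cutoff Hamiltonians converge to $K_P$ as maps $\cQ\to\cQ^*$, so $\Phi_P$ is a ground
state of $K_P$. By (I2) and (I3), it is analytic in $P$ with values in $\cD_\mu$.

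Put $\sigma=t^{-\beta}$ and $y=0$. There are $O(t^{3\epsilon})$ cubic cells $\mathcal G_j$, with
indicator functions $\one_j$. Let $v_j$ be the value of $v_P^\sigma$ at the center of
$\mathcal G_j$. In the present notation, the definition of \cite{CFP1} reads
\[
 e^{-iHt}\psi_{h,\kappa}(t)=\sum_jU^\sigma_{v_j}u[\xi_j],\qquad
 \xi_j=\one_j\,h\,e^{i\gamma_t(v_j,v_P^\sigma)}e^{i(E_P-E^\sigma_P)t}\,
 W(f^\sigma_{v_j}-f^\sigma_{v^\sigma_P})\Phi^\sigma_P .
\]
After the radial integration, and with $d=1-\omega\cdot v$, the phase is
\[
 \gamma_t(v',v)=-\int_{S^2}d\omega\,\frac{v\cdot s_{v'}(\omega)}d
 \int_1^t\frac{\sin(\tau^{1-\theta}d)-\sin(\sigma\tau d)}\tau\,d\tau .
\]
Up to an error $O(t^{\theta-1}+t\sigma)$, it equals
\begin{equation}\label{ginf}
 \gamma_\infty(v',v)=-\frac1{1-\theta}\int_{S^2}d\omega\,\frac{v\cdot s_{v'}(\omega)}d
 \int_d^\infty\frac{\sin r}r\,dr .
\end{equation}
Define $\eta_j=\one_j\eta$ and
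$\xi_j'=\one_jh\,e^{i\gamma_\infty(v_j,v_P)}W(f_{v_j}^\sigma-f_{v_P}^\sigma)\Phi_P$. We have
$\|f_v^\sigma-f_{v'}^\sigma\|\le C|v-v'|\log^{1/2}t$. By the assumptions on $\beta$ and
$\epsilon$, it follows that
\begin{equation}\label{cells}
 \|\xi_j-\xi'_j\|_2=o(t^{-3\epsilon}),\qquad
 \|\xi_j'-\eta_j\|_2\le Ct^{-\epsilon}(\log t)\,|\mathcal G_j|^{1/2}.
\end{equation}

Let $X_j=\{x:|x/t-v_j|\le C_0t^{-\epsilon}\}$, with $C_0$ large. Outside $X_j$, both $u[\xi'_j]$
and $u[\eta_j]$ have norm $o(t^{-3\epsilon})$. To see this, mollify $\one_jh$ on the scale
$t^{-1/2}$, which costs $O(t^{-1/4})$ in $L^2$. For $x\notin X_j$, each integration by parts in
$P$ then gains a factor $Ct^{1/2}/|x-tv_j|\le Ct^{\epsilon-1/2}$. Together with \eqref{norm}, this
gives
\[
 e^{-iHt}\psi_{h,\kappa}(t)-\Psi_\eta(t)
 =\sum_j\one_{X_j}\big(U^\sigma_{v_j}u[\xi_j']-U_{x/t}\,u[\eta_j]\big)+o(1).
\]
On $X_j$, Lemma \ref{U}(i) and the definition of $U_v^\sigma$ show that
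\[
 \|(U^\sigma_{v_j}-U_{x/t})\varphi\|\le C(t^{-\epsilon}\log t+t\sigma)\,\|(N+1)^{1/2}\varphi\| .
\]
By this and \eqref{cells}, the $j$-th term has norm $o(1)|\mathcal G_j|^{1/2}$, uniformly in $j$.
The map $P\mapsto v_P$ is bi-Lipschitz by (I3), so the sets $X_j$ have bounded overlap. Hence the
sum tends to zero, and Theorem \ref{comp} follows.\qed

\appendix
\section{Proof of Theorem \ref{spec}}

We add the soft modes shell by shell, as in Pizzo's iterative perturbation theory
\cite{P1,CFP2}, but allow complex momenta. The parameters are adjusted at each step, as in
\cite{BFS,GH}. The ground state may be degenerate, and no symmetry of the kind used in \cite{HL}
is available. We therefore enforce the degeneracy by matrix-valued counterterms, and show
afterwards that they vanish. Such counterterms are familiar from KAM theory \cite{Mo}. The use of
second derivatives of $E_P$ at almost every point, together with the pull-through formula and
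compactness, follows \cite{HS}.

Let $\cF_\sigma\subset\cF$ be the subspace without photons in $|k|\le\sigma$, and $\cF_0=\cF$. The
\emph{compression} of a form to $\cF_\sigma$ is its restriction to $\cQ\cap\cF_\sigma$.
Hamiltonians are regarded as maps $\cQ\to\cQ^*$, and invertibility is meant in this sense. With
$g_v=G+kf_v$, the identity
\begin{equation}\label{id}
 H^f-\phi(|k|f_v)+v\cdot\big(-P^f+\phi(g_v)\big)=d\Gamma(\omega_v)
\end{equation}
holds for the modes in any region of momentum space.

\subsection{Good momenta}
Let $A\ge2$. We call $P$ \emph{$A$-good} if $|P|\le A$, the gradient $v=v_P$ exists, and for all
$q$,
\begin{equation}\label{good}
 E_{P-q}\ge E_P-(1-A^{-1})|q|,\qquad E_{P-q}\ge E_P-v\cdot q-Aq^2 .
\end{equation}
By Alexandrov's theorem, almost every $P\in\cR$ is $A$-good for some $A$. For such $P$, put
$L=K_P-E_P$ and $\Gamma=\Pi_P-v$. By \eqref{id},
$L=\frac12\Gamma^2+d\Gamma(\omega_v)+\text{const}$. For real $|Q|\le\lambda$, let
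\[
 L(\lambda,Q)=H_{P-Q}[f_v]-E_P+\lambda=L-Q\cdot\Gamma+\tfrac12Q^2+\lambda-v\cdot Q .
\]
With constants depending only on $A,\alpha,\Lambda$,
\begin{equation}\label{ap}
 L(\lambda,Q)\ge\frac\lambda A,\qquad
 L(\lambda,Q)\ge c(L+\lambda)\ \text{ if }\lambda\le\Lambda+1,\qquad
 \pm\Gamma_i\le\frac C{\sqrt\lambda}(L+\lambda).
\end{equation}
The first bound is the first inequality in \eqref{good}. The second inequality in \eqref{good}
gives $L-q\cdot\Gamma+(A+\frac12)q^2\ge0$. Taking $|q|=\sqrt\lambda$ yields the third bound. Taking
$q=2Q$ yields $L(\lambda,Q)\ge\frac12L-C\lambda^2$, and a convex combination with the first bound
gives the second. The bounds \eqref{ap} pass to the compressions $L^\sigma$, $\Gamma^\sigma$ and
$L^\sigma(\lambda,Q)$.

\begin{lemma}\label{pull}
Let $0\le\sigma\le1$, and let $X$ be the spectral projection of $L^\sigma$ for $[0,\sigma/(2A)]$.
If $\psi\in\operatorname{Ran}X$, then
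$\|b(k)\psi\|\le C|k|^{-1}\one_{|k|\le\Lambda}\|\psi\|$ for almost all $k$. The rank of $X$ is
bounded independently of $\sigma$.
\end{lemma}

\begin{proof}
Let $N'$ be the number of photons with $|k|>\varrho>0$, and let $S=\min(N',n)^{1/2}$. The operator
$L^\sigma$ changes $N'$ by at most two. Hence $[S,[S,L^\sigma]]$ is a bounded form on $\cQ$,
uniformly in $n$. The IMS formula and $N'\le H^f/\varrho$ then show that $N'^{1/2}\psi\in\cQ$. This
justifies the pull-through formula
\[
 L_k\,b(k)\psi=b(k)L^\sigma\psi-g_v(k)\cdot(\Gamma^\sigma-k/2)\psi,\qquad
 L_k=L^\sigma(|k|,k),\quad|k|>\sigma .
\]
Since $\|L_k^{-1}\|\,\|L^\sigma X\|\le\frac12$, iteration gives $b(k)\psi=g_v(k)\cdot Y(k)\psi$,
where
\[
 Y(k)=-\sum_{n\ge0}L_k^{-n-1}(\Gamma^\sigma-k/2)(L^\sigma)^nX .
\]
For $|k|\le\Lambda$, \eqref{ap} implies $\|L_k^{-1}\Gamma^\sigma X\|\le C|k|^{-1/2}$. As
$|g_v|\le C|k|^{-1/2}\one_{|k|\le\Lambda}$, the first claim follows.

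On $\max(\varrho,\sigma)<|k|\le\Lambda$, the function $Y$ is Lipschitz in norm, uniformly in
$\sigma$. Let $\mathfrak h_0$ be spanned by the components of $g_v$, restricted to finitely many
small cells that cover this region. If $\varrho$ and the cells are small, every unit vector in
$\operatorname{Ran}X$ has expected photon number at most $\frac14$ in $\mathfrak h_0^\perp$. Its
total expected photon number is at most $C$. For large $n$, the projection onto the vectors with
at most $n$ photons, all in $\mathfrak h_0$, is therefore injective on $\operatorname{Ran}X$. Both
$n$ and $\dim\mathfrak h_0$ are bounded independently of $\sigma$.
\end{proof}

Let $e_1(P,\sigma)\le e_2(P,\sigma)\le\dots$ be the min-max values of $L^\sigma$. Let $m(P)$ be
the number of indices $j$ for which $e_j(P,\sigma)/\sigma\to0$ as $\sigma\to0$. It is finite by
Lemma \ref{pull}.

\subsection{A holomorphic family with counterterms}
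Fix an $A$-good momentum $P_0$, and let $v_0=v_{P_0}$ and $m=m(P_0)$. Until further notice, $L$
and $\Gamma$ refer to $P_0$. There are $0<\gamma\le1/(4A)$ and arbitrarily small $\sigma_0$ such
that $e_{m+1}(P_0,\sigma_0)\ge2\gamma\sigma_0$. For such $\sigma_0$, let
$\cV\subset\cF_{\sigma_0}$ be spanned by the $m$ lowest eigenvectors of $L^{\sigma_0}$, and let
$\pi_*$ be the orthogonal projection onto $\cV$. Then $\|L^{\sigma_0}\pi_*\|=o(\sigma_0)$.
Constants may now depend on $\gamma$, but not on $\sigma_0$.

The parameters are $\sfp=(P,\tau,\mathfrak e)\in\CC^5$, near $\sfp_0=(P_0,0,\alpha^{1/2})$, with
$|\tau|\le\mu_0:=1/200$. Here $\mathfrak e$ replaces $\alpha^{1/2}$ in $G$, and $\phi(g)$ is now
read as
\[
 \int g(k)\big(e^{i\tau\ell(k)}b^*(k)+e^{-i\tau\ell(k)}b(k)\big)\,dk .
\]
The counterterms are $\Theta=(\Theta_0,\vec\Theta)\in\operatorname{End}(\cV)^4$. Write
$\Theta_i=\theta_i+\Theta_i'$, with $\theta_i$ scalar and $\Theta'_i$ traceless. We extend
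$\Theta_i'$ by zero on $\cF_{\sigma_0}\ominus\cV$, and let it act trivially on the modes below
$\sigma_0$. Put $v=v_0-\vec\theta$; we shall always have $|v|\le1-2\gamma$. Define
\begin{gather*}
 f=f_{v_0}\one_{|k|>\sigma_0}+f_v\one_{|k|\le\sigma_0},\qquad
 u=-d\Gamma(k\one_{|k|\le\sigma_0})+\phi(g_v\one_{|k|\le\sigma_0}),\\
 \cK=H_P[f]-d(v)+\Theta_0+\vec\Theta'\cdot u,\qquad J=\Pi_P[f]-v+\vec\Theta' .
\end{gather*}
Let $\cK_\sigma$ and $J_\sigma$ be the compressions. The holomorphic scalar function $d(v)$ is
chosen such that, at $\sfp=\sfp_0$,
\begin{equation}\label{K0}
 \cK_{\sigma_0}=L^{\sigma_0}+p\cdot\Gamma^{\sigma_0}+\Theta_0,\qquad
 J_{\sigma_0}=\Gamma^{\sigma_0}+p+\vec\Theta,
\end{equation}
where $p=\int_{|k|\le\sigma_0}\big(2G(f_{v_0}-f_v)+k(f_{v_0}^2-f_v^2)\big)dk=O(\sigma_0)$. It is
real for real $v$, and $d(v_0)=E_{P_0}$.

For $q\in\CC^3$, $z\in\CC$ and real $|Q|\le\lambda$, set
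\[
 \cK_\sigma(q)=\cK_\sigma+q\cdot J_\sigma+\tfrac12q^2,\qquad
 T_\sigma(\lambda,Q)=\cK_\sigma(q-Q)+\lambda-v\cdot Q-z .
\]
The variables $\lambda$ and $Q$ stand for the energy and momentum of softer photons. We use the
weights
\[
 B=1+\lambda+H^f+(P^f+Q)^2,\qquad\tn X=\|B^{1/2}XB^{1/2}\|,\qquad
 w_\sigma(\lambda)=\sigma^{1/4}\min(\lambda+\sigma,1)^{3/4}.
\]
For $\lambda\le1$, all these norms are equivalent to the one with $\lambda=0$, which is meant when
no $\lambda$ is specified.

\subsection{Adding a shell}
Let $0\le\sigma'<\sigma\le\sigma_0$. Denote by $H_{sh}$ and $P_{sh}$ the energy and momentum of
the modes $\sigma'<|k|\le\sigma$, and let $\phi=\phi(g_v\one_{\sigma'<|k|\le\sigma})$. By
\eqref{id}, $T_{\sigma'}(\lambda,Q)=D+\sI$, where
\begin{equation}\label{split}
 D=T_\sigma(\lambda+H_{sh},Q+P_{sh}),\qquad
 \sI=\tfrac12(\phi\cdot Y+Y\cdot\phi)+\tfrac12\big(\phi^2-\ip\Omega{\phi^2\Omega}\big),
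\end{equation}
and $Y=J_\sigma+q-Q-P_{sh}$. The operator $D$ is a direct integral over the photon configurations
in the shell. Put $\tilde B=w_\sigma(\lambda+H_{sh})B$.

\begin{lemma}\label{shell}
Let $M_1\ge1$, and let $\sigma_0$ be small enough in terms of $M_1$. Assume that
\begin{itemize}
\item[(i)] $\tn{(\cK_\sigma(q)+\gamma\sigma)^{-1}}\le M_1/\sigma$ for all $|q|\le\sigma^{2/3}$;
\item[(ii)] for given $|q|\le\frac12\sigma^{2/3}$, $|Q|\le\lambda$ and $|z|\le\lambda+\sigma$, the
operator $\hat R=\tilde B^{1/2}D^{-1}\tilde B^{1/2}$ exists and has norm at most $M_1$.
\end{itemize}
Then, for the values in (ii), $T_{\sigma'}$ is invertible and
$\|\tilde B^{1/2}(T_{\sigma'}^{-1}-D^{-1})\tilde B^{1/2}\|\le\sigma^{1/100}$.
\end{lemma}

\begin{proof}
Let $\hat\sI=\tilde B^{-1/2}\sI\tilde B^{-1/2}$. Decompose the space into the bands
$j\sigma\le\lambda+H_{sh}<(j+1)\sigma$. The operator $Y$ preserves the bands. The field $\phi$
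changes $j$ by at most one, and its norm on the $j$-th band is at most
$C\sigma^{1-\mu_0}(j+1)^{1/2}$. Both $Y$ and $\phi$, and their adjoints, are bounded relative to
$B^{1/2}$. Thus the blocks of $\hat\sI$ adjacent to the $j$-th band have norm at most
\[
 C\,\frac{\sigma^{1-\mu_0}(j+1)^{1/2}}{w_\sigma(j\sigma)\,(1+j\sigma)^{1/2}}
 \le C\sigma^{-\mu_0}\max\{(j+1)^{-1/4},\sigma^{1/4}\}.
\]
Let $j_0=\sigma^{-1/12}$, and let $\one_<$ be the projection onto $\lambda+H_{sh}\le j_0\sigma$.
We obtain
\[
 \|\hat\sI\|\le C\sigma^{-\mu_0},\qquad
 \|\hat\sI-\one_<\hat\sI\one_<\|\le C\sigma^{1/48-\mu_0}.
\]

On the range of $\one_<$, we have $\sigma B\le\tilde B\le Cj_0\sigma B$. There, $\sI$ equals
$\phi\cdot(J_\sigma+q)$ up to an operator of norm $Cj_0^{3/2}\sigma^{2-2\mu_0}$. Let
$R_0=(\cK_\sigma(q)+\gamma\sigma)^{-1}$. Its gradient in $q$ is $-R_0(J_\sigma+q)R_0$, so (i) and
Cauchy's estimate give
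\[
 \tn{R_0(J_\sigma+q)R_0}\le C\sigma^{-5/3}.
\]
On the range of $\one_<$, the difference $D-R_0^{-1}$ has norm at most $Cj_0\sigma$ as a map
$\cQ\to\cQ^*$. By the resolvent identity, $D^{-1}=A_1R_0=R_0A_2$ there, where $A_1$ on $\cQ$ and
$A_2$ on $\cQ^*$ have norm at most $Cj_0$. Since $R_0$ commutes with $\phi$ and with $\one_<$,
\[
 \|\hat R\one_<\hat\sI\one_<\hat R\|
 \le Cj_0\sigma\cdot j_0^2\cdot\sigma^{1-\mu_0}j_0^{1/2}\cdot\sigma^{-5/3}
 +Cj_0^{3/2}\sigma^{1-2\mu_0}\le C\sigma^{1/24-\mu_0}.
\]
Altogether $\|\hat R\hat\sI\hat R\|\le C\sigma^{1/48-\mu_0}$, and hence
$\|(\hat\sI\hat R)^2\|\le\frac12$. So $1+\hat\sI\hat R$ has an inverse, of norm at most
$C\sigma^{-\mu_0}$. It follows that
\[
 \tilde B^{1/2}T_{\sigma'}^{-1}\tilde B^{1/2}
 =\hat R-\hat R\hat\sI\hat R\,(1+\hat\sI\hat R)^{-1}.
\]
The last term is $O(\sigma^{1/48-2\mu_0})$, and $1/48-2\mu_0>1/100$.
\end{proof}

\subsection{The induction}
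We choose a large constant $M$ and a small constant $\delta\le\gamma^2/500$. Then we choose a small
ratio $\rho$, then $\sigma_0$, and finally a small polydisc $\mathcal N$ centered at $\sfp_0$. Put
$\sigma_n=\rho^n\sigma_0$ and $r_n=\sigma_n^{2/3}$. The admissible values of $(\lambda,Q,z)$ are
\[
 \cZ_n=\{\lambda=0,\ Q=0,\ |z|=\gamma\sigma_n\}\cup
 \{\lambda\ge\gamma\sigma_n/4,\ |Q|\le\lambda,\ |z|\le\gamma\lambda\}.
\]
Let $\pi_n(q)$ be the Riesz projection of $\cK_{\sigma_n}(q)$ for the disc $|z|<\gamma\sigma_n$,
extended by zero to $\cF$. The induction hypothesis $(\mathrm H_n)$ states that, for $|q|\le r_n$,
\[
 w_{\sigma_n}(\lambda)\,\tn{T_{\sigma_n}^{-1}}\le M\ \text{ on }\cZ_n,\qquad
 \tn{\pi_n(q)-\pi_*}\le\frac18+\sum_{j<n}\sigma_j^{1/100}.
\]
The last sum is less than $\frac18$. Under $(\mathrm H_n)$, the projection $\pi_n$ has rank $m$,
and we define
\[
 \sh_n(q)=\pi_*\,\cK_{\sigma_n}(q)\pi_n(q)\,\pi_*\in\operatorname{End}(\cV).
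\]
The contour integral gives $\|\sh_n\|\le M\sigma_n$. With $S=\pi_*\pi_n\pi_*|_\cV$, we have
$\pi_n=\pi_n\pi_*S^{-1}\pi_*\pi_n$. Therefore
\begin{equation}\label{Kpi}
 \|\cK_{\sigma_n}(q)\pi_n(q)\|\le\|\pi_n\|^2\|S^{-1}\|^2\|\sh_n(q)\|\le3\|\sh_n(q)\| .
\end{equation}
Let
\[
 \sx_n=\sigma_n^{-1}\big(\sh_n(0),\,r_n\nabla\sh_n(0)\big),\qquad
 \sy_0=\sigma_0^{-1}(\Theta_0,\,r_0\vec\Theta),\qquad\sy_{n+1}=\Delta\sx_n,
\]
where $\Delta(X_0,\vec X)=(\rho^{-1}X_0,\rho^{-1/3}\vec X)$. The norm on
$\operatorname{End}(\cV)^4$ is the sum of the four operator norms.

\begin{lemma}\label{start}
If $\sfp\in\mathcal N$ and $\|\sy_0\|<3\delta$, then $(\mathrm H_0)$ holds and
$\|\sx_0-\sy_0\|\le\delta/4$. Moreover, $m\ge1$.
\end{lemma}

\begin{proof}
Let first $\sfp=\sfp_0$, and put $S=L^{\sigma_0}(\lambda,Q)+\sigma_0$. Then $B\le C(S+1)$ and
$S\ge\lambda/A+\sigma_0$, so that $w_{\sigma_0}(\lambda)B\le CS$. By the choice of $\gamma$ and by
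\eqref{ap}, we have $\|S^{1/2}(L^{\sigma_0}(\lambda,Q)-z)^{-1}S^{1/2}\|\le C$ on $\cZ_0$. From
\eqref{K0},
\[
 T_{\sigma_0}=L^{\sigma_0}(\lambda,Q)-z+\big[\Theta_0+q\cdot\vec\Theta\big]
 +\big[(p+q)\cdot(\Gamma^{\sigma_0}-Q)+q\cdot p+\tfrac12q^2-Q\cdot\vec\Theta'\big].
\]
Relative to $S$, the first bracket has form bound $3\delta$, and the second has form bound
$O(\sigma_0^{1/6})$. For the latter, use \eqref{ap} if $\lambda\le1$, and $B\le CS$ if
$\lambda\ge1$. A Neumann series gives the resolvent bound.

The operator $L^{\sigma_0}+\Theta_0+q\cdot\vec\Theta$ has Riesz projection $\pi_*$, and on $\cV$
it equals $\Theta_0+q\cdot\vec\Theta+o(\sigma_0)$. Contour integration and Cauchy's estimate
therefore give $\tn{\pi_0-\pi_*}+\|\sx_0-\sy_0\|=o(1)$ as $\sigma_0\to0$. As a form relative to
$B$, the operator $T_{\sigma_0}$ is continuous in $\sfp$, uniformly in the other variables. So the
estimates persist on a small polydisc $\mathcal N$.

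Suppose that $m=0$, so that there are no counterterms and $v=v_0$. By \eqref{ap}, we then have
$L^{\sigma_0}(\lambda,Q)\ge cS\ge c'w_{\sigma_0}(\lambda)B$ for all $|Q|\le\lambda$. Apply Lemma
\ref{shell} at $\sfp_0$, with $\sigma=\sigma_0$, $\sigma'=0$, and $q$, $Q$, $\lambda$, $z$ all
zero. It shows that $L$ is invertible, contrary to $\inf\operatorname{spec}L=0$.
\end{proof}

\begin{lemma}\label{step}
If $(\mathrm H_n)$ holds and $\|\sy_{n+1}\|<3\delta$, then $(\mathrm H_{n+1})$ holds. Moreover,
$\tn{\pi_{n+1}(q)-\pi_n(q)}\le\sigma_n^{1/100}$ for $|q|\le r_{n+1}$, and
$\|\sx_{n+1}-\sy_{n+1}\|\le4\sigma_n^{1/100}\le\delta/4$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_n$, $\sigma'=\sigma_{n+1}$ and $c_1=\gamma^2/5$. Note that
$\rho w_\sigma\le w_{\sigma'}\le\rho^{1/4}w_\sigma$. For $|q'|\le2r_{n+1}$, Taylor's formula,
Cauchy's estimate and \eqref{Kpi} give
\begin{equation}\label{small}
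 \|\cK_\sigma(q')\pi_n(q')\|\le3\sigma\,(6\delta\rho+8M\rho^{4/3})\le c_1\sigma'/2 .
\end{equation}
We claim that
\begin{equation}\label{half}
 w_{\sigma'}(\lambda)\,\tn{T_\sigma^{-1}}\le M/2\qquad
 \text{on }\cZ_{n+1},\text{ for }|q|\le r_{n+1}.
\end{equation}
If $\lambda\ge\gamma\sigma/4$, the point lies in $\cZ_n$, and the left side is at most
$\rho^{1/4}M$. Otherwise $T_\sigma=\cK_\sigma(q')-z'$, with $q'=q-Q$ and $z'=z-\lambda+v\cdot Q$.
Here $|q'|\le2r_{n+1}$ and $c_1(\lambda+\sigma')\le|z'|\le\gamma\sigma/2$. By \eqref{small},
$T_\sigma$ is invertible, and
\[
 T_\sigma^{-1}=\pi_n\big(\cK_\sigma(q')\pi_n-z'\big)^{-1}\pi_n
 +\frac1{2\pi i}\oint_{|\zeta|=\gamma\sigma}\frac{(\cK_\sigma(q')-\zeta)^{-1}}{\zeta-z'}\,d\zeta .
\]
Since $\tn{\pi_n}\le C$, the two terms have norms at most $C/|z'|$ and $CM/\sigma$. Now
$w_{\sigma'}(\lambda)\le\min(\lambda+\sigma',\rho^{1/4}\sigma)$, so the left side of \eqref{half}
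is at most $C+C\rho^{1/4}M$. This proves \eqref{half}, for $M$ large and then $\rho$ small.

Adding photons of the shell to $(\lambda,Q)$ does not lead out of $\cZ_{n+1}$. Hence \eqref{half}
applies to every fiber of $D$, and Lemma \ref{shell} can be used with $M_1=M/\rho$. On
$\cZ_{n+1}$ it yields
\[
 w_{\sigma'}(\lambda)\,\tn{T_{\sigma'}^{-1}-D^{-1}}\le\sigma^{1/100},\qquad
 w_{\sigma'}(\lambda)\,\tn{T_{\sigma'}^{-1}}\le M .
\]
Take $\lambda=0$ and integrate over $|z|=\gamma\sigma'$. On vectors that contain a photon of the
shell, $D^{-1}$ is holomorphic inside this circle. On the other vectors it is the resolvent of
$\cK_\sigma(q)$, and by \eqref{small} the circle encloses the spectrum that belongs to $\pi_n$.
Thus $\tn{\pi_{n+1}-\pi_n}\le\sigma^{1/100}$ and
$\|\sh_{n+1}-\sh_n\|\le\sigma'\sigma^{1/100}$. Cauchy's estimate gives the bound on
$\sx_{n+1}-\sy_{n+1}$.
\end{proof}

For $\sfp\in\mathcal N$, let $\mathcal U_n$ be the set of $\Theta$ such that $\|\sy_j\|<3\delta$
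for all $j\le n$. On $\mathcal U_n$, the hypothesis $(\mathrm H_n)$ holds and
$\|\sx_n-\sy_n\|\le\delta/4$. All the quantities involved are holomorphic in $(\sfp,\Theta)$.

\begin{lemma}\label{tune}
The intersection of the sets $\mathcal U_n$ is a single point $\Theta(\sfp)$. It is holomorphic in
$\sfp$, and selfadjoint for real $\sfp$.
\end{lemma}

\begin{proof}
We show by induction that $\sy_n$ maps $\mathcal U_n$ bijectively onto the ball $\|\sy\|<3\delta$,
with an inverse that is holomorphic in $(\sy,\sfp)$. Given this for $n$, write
$\sx_n=\sy_n+\mathsf r(\sy_n)$, where $\|\mathsf r\|\le\delta/4$. The equation $\sy_{n+1}=\sy'$
becomes
\[
 \sy_n=\Delta^{-1}\sy'-\mathsf r(\sy_n).
\]
For $\|\sy'\|<3\delta$, the right side has norm at most $\delta$, as
$\|\Delta^{-1}\|\le\rho^{1/3}\le\frac14$. On the ball of radius $\delta$, the map $\mathsf r$ has
Lipschitz constant at most $\frac18$, by Cauchy's estimate. So there is a unique solution. It is
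holomorphic, with Lipschitz constant at most $\frac12$ in $\sy'$.

It follows that $\overline{\mathcal U_{n+1}}\subset\mathcal U_n$ and
$\operatorname{diam}\mathcal U_n\le C2^{-n}$. The holomorphic functions $\sy_n^{-1}(0)$ converge
uniformly to $\Theta(\sfp)$. The last claim follows from uniqueness and from
$\cK(\sfp,\Theta)^*=\cK(\bar\sfp,\Theta^*)$.
\end{proof}

\subsection{Conclusion of the proof}
Let $\cO$ be the set of points that have an open neighborhood in $\cR$ on which (I1) and (I2) hold.
Suppose that $\cR\setminus\cO$ has positive measure. By Egorov's theorem and the monotonicity of
$e_j(P,\sigma)$ in $\sigma$, it contains a set $\Sigma$ of positive measure with the following
properties. All points of $\Sigma$ are $A$-good with the same $A$, they have the same value
$m(P)=m$, and $e_m(P,\sigma)/\sigma\to0$ uniformly on $\Sigma$. We carry out the above
construction at a density point $P_0\in\Sigma$, with $\mathfrak e=\alpha^{1/2}$, and show that
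$P_0\in\cO$.

\medskip\noindent\emph{A. The traceless counterterms vanish.}
Let $P\in\Sigma$ be close to $P_0$, and let $\tau$ be real. Choose
\[
 \Theta'=0,\qquad v=v_P,\qquad\theta_0=d(v_P)-E_P .
\]
Then $\Theta\in\mathcal U_0$, because the gradient of a convex function is continuous on the set
where it exists. Moreover,
\begin{equation}\label{equiv}
 \cK=\mathsf U(K_P-E_P)\mathsf U^*,\qquad J=\mathsf U(\Pi_P-v_P)\mathsf U^*,\qquad
 \mathsf U=e^{i\tau N_\ell}\,W\big((f_{v_0}-f_{v_P})\one_{|k|>\sigma_0}\big),
\end{equation}
and $\mathsf U$ commutes with the projection onto $\cF_\sigma$ for $\sigma\le\sigma_0$.

Suppose that $\Theta\in\mathcal U_n$. Then $\pi_n(0)$ projects onto the $m$ lowest eigenvectors of
$\cK_{\sigma_n}\ge0$, so $\|\sh_n(0)\|\le e_m(P,\sigma_n)$. On $|z|=\gamma\sigma_n$, the resolvent
$R$ of $\cK_{\sigma_n}$ satisfies $\|RJ_{\sigma_n}R\|\le CM^2\sigma_n^{-3/2}$, by $(\mathrm H_n)$
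and \eqref{ap} at $P$. Hence $\|\nabla\sh_n(0)\|\le CM^2\sigma_n^{1/2}$, and
\[
 \|\sy_{n+1}\|\le\rho^{-1}\big(e_m(P,\sigma_n)/\sigma_n+CM^2\sigma_n^{1/6}\big)<3\delta
\]
if $\sigma_0$ is small enough. By induction, $\Theta$ lies in every $\mathcal U_n$, and so
$\Theta=\Theta(\sfp)$. Thus the holomorphic function $\Theta'(P,\tau,\alpha^{1/2})$ vanishes on a
subset of $\RR^4$ of positive measure. It therefore vanishes identically.

\medskip\noindent\emph{B. The energy.}
From now on $\Theta=\Theta(\sfp)$. The projections $\pi_n(0)$ converge in $\tn\cdot$, uniformly on
$\mathcal N$, to a holomorphic projection $\pi(\sfp)$ of rank $m$. Let $\sfp$ be real. Then $v$ and
$\theta_0$ are real, and $\cK$ is unitarily equivalent to $H_P[f_v]-d(v)+\theta_0$.

Taking $Q=0$ and $z=0$ in $(\mathrm H_n)$ shows that $\cK_{\sigma_n}\ge-\sigma_n$. The spaces
$\cQ\cap\cF_{\sigma_n}$ increase, and their union is dense in $\cQ$. Hence $\cK\ge0$, and
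\eqref{Kpi} gives $\cK\pi=0$. It follows that $E_P=d(v)-\theta_0$, which is analytic.

At $q=0$ we have $\pi_nJ_{\sigma_n}\pi_n=\pi_n\nabla_q(\cK_{\sigma_n}(q)\pi_n(q))\pi_n$. By
\eqref{Kpi} and Cauchy's estimate, this is $O(\sigma_n/r_n)$. So $\pi J\pi=0$, and the argument
for \eqref{HF} gives $v=\nabla E_P$. Thus \eqref{equiv} holds for all real $(P,\tau)$ near
$(P_0,0)$. All $P$ close to $P_0$ are good, with a larger $A$: in \eqref{good}, use the smoothness
of $E$ for small $q$, and continuity otherwise. In particular, they belong to $\cR$.

\medskip\noindent\emph{C. The ground states.}
Let now $L=K_P-E_P$ and $\Phi\in\ker L$, and let $\Phi_\sigma$ be the component of $\Phi$ in
$\cF_\sigma$. Split $L$ as in \eqref{split}, with $\sigma'=0$. The equation
$\ip{\Phi_\sigma}{L\Phi}=0$ and Lemma \ref{pull} give
\[
 \ip{\Phi_\sigma}{L^\sigma\Phi_\sigma}=-\ip{\sI\Phi_\sigma}\Phi
 \le C\int_{|k|\le\sigma}|k|^{-1/2}\|b(k)\Phi\|\,dk+C\sigma^2\le C\sigma^{3/2}.
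\]
Since $\cK_{\sigma_n}\ge\gamma\sigma_n$ on the complement of $\operatorname{Ran}\pi_n(0)$, we
conclude that $\mathsf U\Phi\in\operatorname{Ran}\pi$. Thus $\operatorname{Ran}\pi=\ker\cK$. By
\eqref{equiv}, $\pi(P,\tau)=e^{i\tau N_\ell}\pi(P,0)e^{-i\tau N_\ell}$ for real $P,\tau$.

Choose $\varphi_1,\dots,\varphi_m$ in a bounded spectral subspace of $N_\ell$, such that the
vectors $\pi(\sfp_0)\varphi_j$ are linearly independent. The functions
$\tilde\Phi_j(P,\tau)=\pi(P,\tau)e^{i\tau N_\ell}\varphi_j$ are holomorphic. For real arguments,
they satisfy
\[
 \tilde\Phi_j(P,\tau)=e^{i\tau N_\ell}\tilde\Phi_j(P,0).
\]
Pairing with vectors from bounded spectral subspaces of $N_\ell$ extends this identity to complex
arguments. The choice $\tau=-2i\mu$, with small $\mu>0$, shows that
$e^{2\mu N_\ell}\tilde\Phi_j(P,0)$ is holomorphic in $P$.

It remains to apply $W(g)$, with $g=(f_{v_P}-f_{v_0})\one_{|k|>\sigma_0}$. For real $g$, this
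operator equals $e^{-\frac12\int g^2}e^{b^*(g)}e^{-b(\bar g)}$. The latter expression is
holomorphic in $P$ as a bounded map from $D(e^{2\mu N_\ell})$ to $D(e^{\mu N_\ell})$. By Lemma
\ref{pull}, the resulting ground states contain no photons with $|k|>\Lambda$. The Gram--Schmidt
procedure now gives (I2). Hence $P_0\in\cO$, which is a contradiction. So $\cR\setminus\cO$ has
measure zero.

\medskip\noindent\emph{D. Weak coupling.}
At $\alpha=0$, every $P_0$ with $|P_0|<1$ is good and has $m=1$. There are then no traceless
counterterms, and step A is not needed. Steps B and C apply for all real $(P,\mathfrak e)$ near
$(P_0,0)$; the momenta in question are good because $|P|<1$ and $E$ is smooth near $P$. They show
that the energy and the ground state are jointly analytic in $(P,\mathfrak e)$. At
$\mathfrak e=0$, these equal $P^2/2$ and $\Omega$. Statement (I3) follows by compactness of the
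ball $|P|\le r$.\qed

\begin{thebibliography}{99}

\bibitem{AH} A.~Abdesselam, D.~Hasler, \emph{Analyticity of the ground state energy for massless
Nelson models}, Commun. Math. Phys. 310 (2012), 511--536.

\bibitem{BFS} V.~Bach, J.~Fr\"ohlich, I.~M.~Sigal, \emph{Renormalization group analysis of spectral
problems in quantum field theory}, Adv. Math. 137 (1998), 205--298.

\bibitem{BDG} V.~Beaud, W.~Dybalski, G.~M.~Graf, \emph{Infraparticle states in the massless Nelson
model -- revisited}, arXiv:2105.05723.

\bibitem{BN} F.~Bloch, A.~Nordsieck, \emph{Note on the radiation field of the electron}, Phys. Rev.
52 (1937), 54--59.

\bibitem{CFP1} T.~Chen, J.~Fr\"ohlich, A.~Pizzo, \emph{Infraparticle scattering states in
non-relativistic QED: I. The Bloch--Nordsieck paradigm}, Commun. Math. Phys. 294 (2010), 761--825;
arXiv:0709.2493.

\bibitem{CFP2} T.~Chen, J.~Fr\"ohlich, A.~Pizzo, \emph{Infraparticle scattering states in
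non-relativistic QED: II. Mass shell properties}, J. Math. Phys. 50 (2009), 012103.

\bibitem{DP} W.~Dybalski, A.~Pizzo, \emph{Coulomb scattering in the massless Nelson model II.
Regularity of ground states}, arXiv:1302.5012.

\bibitem{Fr} J.~Fr\"ohlich, \emph{On the infrared problem in a model of scalar electrons and
massless, scalar bosons}, Ann. Inst. H. Poincar\'e A 19 (1973), 1--103.

\bibitem{FP} J.~Fr\"ohlich, A.~Pizzo, \emph{Renormalized electron mass in nonrelativistic QED},
Commun. Math. Phys. 294 (2010), 439--470.

\bibitem{GH} M.~Griesemer, D.~Hasler, \emph{Analytic perturbation theory and renormalization
analysis of matter coupled to quantized radiation}, Ann. Henri Poincar\'e 10 (2009), 577--621.

\bibitem{HH} D.~Hasler, I.~Herbst, \emph{On the self-adjointness and domain of Pauli--Fierz type
Hamiltonians}, Rev. Math. Phys. 20 (2008), 787--800.

\bibitem{HL} D.~Hasler, M.~Lange, \emph{Degenerate perturbation theory for models of quantum field
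theory with symmetries}, arXiv:2210.16799.

\bibitem{HS} D.~Hasler, O.~Siebert, \emph{Ground states for infrared renormalized
translation-invariant non-relativistic QED}, arXiv:2207.09559.

\bibitem{Hi} F.~Hiroshima, \emph{Self-adjointness of the Pauli--Fierz Hamiltonian for arbitrary
values of coupling constants}, Ann. Henri Poincar\'e 3 (2002), 171--201.

\bibitem{FK} P.~P.~Kulish, L.~D.~Faddeev, \emph{Asymptotic conditions and infrared divergences in
quantum electrodynamics}, Theor. Math. Phys. 4 (1970), 745--757.

\bibitem{Mo} J.~Moser, \emph{Convergent series expansions for quasi-periodic motions}, Math. Ann.
169 (1967), 136--176.

\bibitem{P1} A.~Pizzo, \emph{One-particle (improper) states in Nelson's massless model}, Ann. Henri
Poincar\'e 4 (2003), 439--486.

\bibitem{P2} A.~Pizzo, \emph{Scattering of an infraparticle: the one particle sector in Nelson's
massless model}, Ann. Henri Poincar\'e 6 (2005), 553--606.

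\bibitem{Sp} H.~Spohn, \emph{Dynamics of Charged Particles and Their Radiation Field}, Cambridge
University Press, 2004.

\end{thebibliography}

\end{document}
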